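\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema*}{Theorem A}
\newtheorem*{theoremb*}{Theorem B}
\newtheorem*{theoremc*}{Theorem C}
\newtheorem*{theoremd*}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\bn}{{\bf n}}

\title{Finsler spaces with prescribed minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finsler manifold, inverse problem, minimal hypersurface, Holmes--Thompson area, path geometry}
\subjclass[2020]{53C60, 49N45, 53A10, 35A01}

\begin{document}

\begin{abstract}
We show that, in any dimension, a family of hypersurfaces with one member tangent to each hyperplane consists locally of area-minimizing hypersurfaces of a Finsler metric. For surfaces this is a theorem of \'Alvarez Paiva and Berck. We also show that the global form of their theorem fails in every dimension greater than two, and that the local form fails in every codimension greater than one.
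\end{abstract}

\maketitle

\section{Introduction}

This paper is about an inverse problem in the spirit of Hilbert's fourth: {\sl given a family of hypersurfaces with exactly one member tangent to each tangent hyperplane, find a Finsler metric for which all the members minimize area.}

On a surface the members are curves and area is length. In that case \'Alvarez Paiva and Berck \cite{AB10} proved that every reversible path geometry is locally the system of geodesics of a Finsler metric. When the paths are the fibers of a fibration of the space of line elements, they obtained the metrics globally from a Crofton formula. Their formula attaches Finsler metrics to families of hypersurfaces in any dimension, but beyond dimension two they leave open how the metrics and the hypersurfaces are related.

If one raises the dimension and continues to prescribe curves, their theorem becomes false, as shown by Douglas \cite{Do} and by Kruglikov and Matveev \cite{KM}. We show that if one prescribes hypersurfaces instead, the local theorem holds in all dimensions. The closest earlier work concerns hyperplanes. The integrands for which they are extremal were studied in \cite{GS,AB06}, and the Riemannian metrics for which they are minimal were classified by Hangan \cite{Ha}. Ambrozio, Marques and Neves \cite{AMN} constructed Riemannian metrics on spheres having families of minimal hypersurfaces of the above kind (see also \cite{Lange}). In their construction the family is one of the unknowns, whereas here it is arbitrary and given in advance.

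\begin{definition*}
A {\sl hypersurface geometry} on an $n$-manifold $M$ is a smooth foliation of the bundle $S^*M$ of cooriented contact elements by Legendrian submanifolds on which the projection to $M$ is an immersion. The projected leaves are its {\sl members}. The geometry is {\sl reversible} if reversing coorientations takes leaves to leaves.
\end{definition*}

An {\sl area integrand} assigns to each nonzero covector $\xi\in T_x^*M$ a density $\varphi(x,\xi)|dx|$, smoothly and positively homogeneously of degree one in $\xi$. In coordinates, a hypersurface $\Sigma$ with unit conormal $\nu$ has area $\int_\Sigma\varphi(x,\nu)\,d\sigma$. The integrand is {\sl elliptic} if it is positive and the Hessian $\varphi_{\xi\xi}$ is positive definite transversally to $\xi$. The members {\sl minimize area in} $U$ if each compact connected piece of a member in $U$ has the least area among the cooriented hypersurfaces in $U$ with the same oriented boundary. Minkowski norms and Finsler metrics are smooth, reversible and quadratically convex, as in \cite{AB10}.

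The paper has two parts, one on existence and one on obstructions.

\medskip
\noindent{\sl Part I. Metrics with prescribed minimal hypersurfaces.}

\begin{theorema*}
Let $M$ be a manifold of dimension $n\ge2$ with a reversible hypersurface geometry, and let $x_0\in M$. Every Minkowski norm on $T_{x_0}M$ extends to a Finsler metric on a neighborhood $U$ of $x_0$ for which the members minimize the Holmes--Thompson area in $U$. If the norm is Euclidean, the same holds with the Hausdorff measure in place of the Holmes--Thompson area.
\end{theorema*}

For $n=2$ this contains Corollary~3.4 of \cite{AB10}. We deduce it from a result on integrands, which needs no reversibility and also says how many solutions there are. Take coordinates centered at $x_0$, let $S\subset\R^n$ be the unit sphere, and set
$$
H=\{(x,\xi)\in\R^n\times S: x\cdot\xi=0\}.
$$
Let $\G_N$ be the space of smooth functions on $H$ that are polynomials of degree at most $N$ on each hyperplane $\xi^\perp$. For a function $\varphi(x,\xi)$, let $R_N\varphi\in\G_N$ be the restriction to $H$ of its Taylor polynomial of order $N$ in $x$.

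\begin{theoremb*}
Consider any hypersurface geometry near $x_0$. Let $N\ge0$, and let $h\in\G_N$ be such that the homogeneous extension of $h(0,\cdot)$ is elliptic. There is an elliptic integrand $\varphi$ on a neighborhood $U$ of $x_0$ such that $R_N\varphi=h$ and the members minimize area in $U$. The Taylor polynomial of order $N$ of such an integrand is determined by $h$. If the geometry is reversible and $h$ is even in $\xi$, then $\varphi$ can be chosen even.
\end{theoremb*}

Thus, to every finite order, the solutions are parameterized by one free function of $2n-2$ variables. When $n=2$ an elliptic integrand is a possibly non-reversible Finsler metric, so the setting of Question~2 in \cite{AB10} is included. Our concern, however, is with $n\ge3$.

\medskip
\noindent{\sl Part II. The limits of the theorem.}
One would like to have the global statement of \cite[Theorem~3.3]{AB10} in all dimensions. It is false, even for analytic perturbations of the standard example.

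\begin{theoremc*}
Let $n\ge3$. On $S^n$ and on $\R P^n$ there are reversible real-analytic hypersurface geometries, arbitrarily close to the family of equators and with leaves the fibers of a fibration, whose members are not all extremal for any globally defined positive integrand that is convex in $\xi$.
\end{theoremc*}

The Holmes--Thompson and Hausdorff area integrands of a Finsler metric are positive and convex \cite{AT,Bu}. In particular, none of the metrics that the Crofton formula of \cite{AB10} attaches to these families makes all their members minimal. The restriction to hypersurfaces cannot be removed either.

\begin{theoremd*}
Let $1\le\ell\le n-2$. There are arbitrarily small perturbations of the family of $\ell$-planes in $\R^n$, with exactly one member tangent to each tangent $\ell$-plane, whose members are not all extremal for any elliptic $\ell$-dimensional integrand defined near the origin.
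\end{theoremd*}

Here ellipticity means the strict Legendre--Hadamard condition. The case $\ell=1$ is due to the authors of \cite{Do,KM}.

\section{The equation of a family of hypersurfaces}

We work in a chart centered at $x_0$. A function of $(x,\xi)$ has {\sl degree} $m$ if it is smooth for $\xi\ne0$ and positively homogeneous of degree $m$ in $\xi$. We identify it with its restriction to $|\xi|=1$.

Given $(x,\xi)$, choose a defining function $u$ for the member tangent to this contact element, with $du(x)=\xi$. Let $A(x,\xi)$ be the symmetric matrix that annihilates $\xi$ and agrees with the Hessian of $u$ as a quadratic form on $\xi^\perp$. Up to sign, $A$ is $|\xi|$ times the second fundamental form of the member. It is therefore independent of $u$ and has degree one. Define
$$
L\varphi=\sum_i\frac{\partial^2\varphi}{\partial x_i\partial\xi_i}
+\sum_{i,j}A_{ij}\frac{\partial^2\varphi}{\partial\xi_i\partial\xi_j}.
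$$
This operator takes functions of degree one to functions of degree zero.

\begin{proposition}\label{equation}
The members are all extremal for $\varphi$ if and only if $L\varphi=0$. If the geometry is reversible and $\varphi$ is a solution, then so is $\varphi(x,-\xi)$.
\end{proposition}

\begin{proof}
By the coarea formula, $\int\varphi(x,du)\,dx$ is the integral of the areas of the level sets of $u$. Hence a level set is extremal if and only if the divergence of $\varphi_\xi(x,du(x))$ vanishes along it. Since $\varphi_{\xi\xi}\,\xi=0$, along a level set that is a member we have
\begin{equation}\label{div}
\operatorname{div}\varphi_\xi(x,du)=(L\varphi)(x,du).
\end{equation}
The last assertion follows from $A(x,-\xi)=-A(x,\xi)$.
\end{proof}

For hyperplanes $A=0$, and this is the equation found in \cite[Section~4]{AB06}. We first solve the equation formally, by the argument that gives the classical decomposition of polynomials into harmonic ones.

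\begin{lemma}\label{formal}
Let $h\in\G_N$ and let $f$ have degree zero. There is a unique polynomial $J$ in $x$ of degree at most $N$, with coefficients of degree one in $\xi$, such that
$$
J|_H=h,\qquad LJ=f+O(|x|^N).
$$
When $f=0$, the coefficients of $J$ are obtained from $h$ by a linear differential operator on $S$.
\end{lemma}

\begin{proof}
Let $V_{d,m}$ be the space of functions of degree $m$ that are homogeneous polynomials of degree $d$ in $x$. Let $D=\sum_i\partial_{x_i}\partial_{\xi_i}$ and let $X$ be multiplication by $x\cdot\xi$. By Euler's identity,
$$
DX=XD+(n+d+m)\quad\text{on }V_{d,m}.
$$
We claim that $DX$ is invertible on $V_{d,0}$ and that its inverse is a differential operator. Put $c_j=j(n+d+1-j)$, so that $c_0=0$ and $c_j>0$ for $1\le j\le d+1$. On $V_{d-j,-j}$ we have
$$
DX+c_j=XD+c_{j+1}.
$$
For $j=d$ this is the nonzero scalar $c_{d+1}$. The identity
$$
(XD+c)^{-1}=c^{-1}\bigl(1-X(DX+c)^{-1}D\bigr)
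$$
now shows, by descending induction on $j$, that $DX+c_j$ is invertible on $V_{d-j,-j}$. The case $j=0$ is the claim.

Extend $h$ off $H$ by projecting $x$ orthogonally onto $\xi^\perp$, and write the extension as $\sum h_d$ with $h_d\in V_{d,1}$. The condition $J|_H=h$ says that the homogeneous parts of $J$ are $J_0=h_0$ and $J_d=h_d+Xw_{d-1}$, with $w_{d-1}\in V_{d-1,0}$. The terms of degree $d-1$ in the equation $LJ=f$ express $DXw_{d-1}$ in terms of $f$, $h_d$ and $J_0,\dots,J_{d-1}$. By the claim they determine $w_0,\dots,w_{N-1}$ successively.
\end{proof}

\section{Local solvability}

Cut off $A$ outside a small ball and regard $x$ as a point of a large flat torus $T^n$. Then $L$ is an operator on the closed manifold $Z=T^n\times S$. Put $Z_r=\{|x|\le r\}\times S$.

\begin{theorem}\label{solvable}
For every $N$ there is $r>0$ such that the map
$$
(L,R_N):C^\infty(Z_r)\longrightarrow C^\infty(Z_r)\oplus\G_N
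$$
is surjective.
\end{theorem}

The difficulty is that a solution must be defined for all $\xi\in S$ at once. The operator $L$ has double characteristics, and some of its bicharacteristics stay forever over a single point $x$. The solvability theorem of Duistermaat and H\"ormander \cite{DH} for operators of real principal type therefore does not apply. We keep their duality scheme, and control the trapped bicharacteristics by an energy identity similar to those used in tomography since Mukhometov \cite{Mu}.

Let $Y_i$ be the orthogonal projection of $\partial/\partial\xi_i$ onto the tangent spaces of $S$. Write $\partial_i=\partial/\partial x_i$ and $T=\sum\xi_i\partial_i$. We have
$$
Y_i\xi_j=\delta_{ij}-\xi_i\xi_j,\qquad \operatorname{div}Y_i=-(n-1)\xi_i,
$$
and $\partial/\partial\xi_i$ acts on functions of degree $m$ as $Y_i+m\xi_i$. It follows that the transpose of $L$ is $P=P_0+P_1$, where
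$$
P_0=\sum_iY_i\partial_i-nT,\qquad
P_1=\sum_{i,j}Y_iA_{ij}Y_j+\sum_ib_iY_i+b_0,
$$
and the $b_i$ are smooth real functions. We write covectors on $Z$ as $(k,\eta)$, with $k\in\R^n$ and $\eta\in\xi^\perp$. The principal symbol of both $L$ and $P$ is $-p$, where
$$
p=k\cdot\eta+A(x,\xi)\eta\cdot\eta .
$$
We denote the norm of $H^s(Z)$ by $\|\cdot\|_s$ and the $L^2$ norm by $\|\cdot\|$, and we put $\|Yw\|^2=\sum\|Y_iw\|^2$.

\begin{lemma}\label{energy}
For all $w\in H^2(Z)$ we have $\|w\|_1\le C(\|Pw\|+\|Yw\|+\|w\|)$.
\end{lemma}

\begin{proof}
We may assume that $w$ is real and smooth. Write $w_i=\partial_iw$ and sum over repeated indices. Two integrations by parts in $x$ give $\int\xi_jw_jY_iw_i=\int\xi_jw_iY_iw_j$. Hence
$$
2\int\xi_jw_jY_iw_i=\int\xi_jY_i(w_iw_j)=\int(n\xi_i\xi_j-\delta_{ij})w_iw_j,
$$
and therefore
\begin{equation}\label{identity}
\langle P_0w,Tw\rangle=-\tfrac12\|\nabla_xw\|^2-\tfrac n2\|Tw\|^2 .
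\end{equation}
To estimate $\langle P_1w,Tw\rangle$, integrate by parts once on $S$ and use $Y_iTw=TY_iw+(Y_i\xi_l)w_l$. The only term that still contains second derivatives is
$$
-\int A_{ij}\,Y_jw\;TY_iw=\tfrac12\int(TA_{ij})\,Y_iw\,Y_jw ,
$$
where we have used the symmetry of $A$. Thus $|\langle P_1w,Tw\rangle|\le C(\|Yw\|+\|w\|)\|w\|_1$. Together with (\ref{identity}) this gives
$$
\|\nabla_xw\|^2\le C(\|Pw\|+\|Yw\|+\|w\|)\|w\|_1 .
$$
The lemma follows on adding $\|Yw\|^2+\|w\|^2$ to both sides.
\end{proof}

\begin{lemma}\label{escape}
There is $r_0>0$ such that every null bicharacteristic of $p$ through a point over $Z_{r_0}$ with $\eta\ne0$ leaves $Z_{r_0}$ in at least one direction.
\end{lemma}

\begin{proof}
Regard $p$ as a function on $T^*(\R^n\times(\R^n\setminus0))$, by the same formula. The function $|\xi|p$ is invariant under $(\xi,\eta)\mapsto(s\xi,\eta/s)$, $s>0$, and $T^*(\R^n\times S)$ is the symplectic quotient of $\{\xi\cdot\eta=0\}$ by this action. Up to parameterization, the null bicharacteristics are therefore the projections of the solutions of
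$$
\dot x=\eta,\qquad\dot\xi=k+2A\eta,\qquad
\dot k=-\partial_x(A\eta\cdot\eta),\qquad\dot\eta=-\partial_\xi(A\eta\cdot\eta)
$$
on which $p=\xi\cdot\eta=0$. Here $|A|+|\partial_xA|\le C|\xi|$ and $|\partial_\xi A|\le C$.

Normalize the initial point so that $|\xi(0)|=|\eta(0)|=1$. Since $|\dot\eta|\le C|\eta|^2$, there is $t_0>0$, depending only on $A$, such that $|\eta(t)-\eta(0)|\le1/2$ for $|t|\le t_0$ as long as the solution exists. Then $|\dot k|\le C|\xi|$ and $|\dot\xi-k|\le C|\xi|$. Integrating, and decreasing $t_0$, we obtain
$$
|\xi(t)-\xi(0)-tk(0)|\le C|t|\,(1+|t||k(0)|).
$$
Choose the sign of $t$ so that $t\,\xi(0)\cdot k(0)\ge0$. Then
$$
|\xi(0)+tk(0)|\ge(1+|t||k(0)|)/\sqrt2 .
$$
After decreasing $t_0$ once more, independently of $k(0)$, we see that $\xi$ stays away from zero and the solution exists up to $|t|=t_0$. At that time $|x(t)-x(0)|\ge t_0/2$, so any $r_0<t_0/4$ will do.
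\end{proof}

\begin{proposition}\label{regularity}
If $g$ is a distribution supported in $Z_{r_0}$ and $Pg\in H^s$, then $g\in H^{s+1}$.
\end{proposition}

\begin{proof}
We first show that $g\in H^{s+1}$ microlocally wherever $\eta\ne0$. Where $p\ne0$ this is elliptic regularity. Where $p=0$ we use H\"ormander's propagation theorem \cite[Theorem~26.1.4]{Ho}: if a second-order operator $P$ has real principal symbol and $Pg\in H^s$, then microlocal $H^{s+1}$ regularity of $g$ propagates along null bicharacteristics. By Lemma~\ref{escape}, the bicharacteristic reaches the region where $g=0$.

Since $g$ belongs to some Sobolev space, it now suffices to show that $g\in H^t$ with $t\le s$ implies $g\in H^{t+1}$. Put $q=|k|^2+|\eta|^2$. Using a fixed quantization on $Z$, let $\Lambda_\varepsilon$ be the operator with symbol
$$
\lambda_\varepsilon(q)=(1+q)^{t/2}(1+\varepsilon q)^{-1},\qquad0<\varepsilon\le1 .
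$$
This is a bounded family in the class $\Psi^t$ of pseudodifferential operators of order $t$. The function $w=\Lambda_\varepsilon g$ lies in $H^2$, and $\|w\|$ is bounded independently of $\varepsilon$.

The Hamiltonian flow of $q$ is the geodesic flow of the product $Z$. It preserves the set $\{\eta=0\}$, on which $p$ vanishes. Hence the Poisson bracket $\{p,q\}$ vanishes on that set, and $\{p,q\}=\sum c_i\eta_i$ with $c_i$ quadratic in $(k,\eta)$. The symbols $c_i\lambda_\varepsilon'(q)/\lambda_\varepsilon(q)$ form a bounded family of order zero, so
$$
[P,\Lambda_\varepsilon]=\sum_iB_{i,\varepsilon}Y_i\Lambda_\varepsilon+E_\varepsilon,
$$
with $B_{i,\varepsilon}$ bounded in $\Psi^0$ and $E_\varepsilon$ bounded in $\Psi^t$. As $g$ and $Pg$ lie in $H^t$, Lemma~\ref{energy} gives
\begin{equation}\label{absorb}
\|w\|_1\le C_1\|Yw\|+C_2,
\end{equation}
with constants independent of $\varepsilon$.

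Given $\delta>0$, choose $Q\in\Psi^0$ microlocally equal to the identity near $\{\eta=0\}$, with principal symbol between $0$ and $1$ and supported in $\{|\eta|\le\delta\sqrt q\}$. Then
$$
\|YQw\|\le C\delta\|w\|_1+C_\delta\|w\|,
$$
with $C$ independent of $\delta$. By the first paragraph, $\|Y(1-Q)w\|$ is bounded independently of $\varepsilon$. Taking $\delta$ small in (\ref{absorb}), we conclude that $\|\Lambda_\varepsilon g\|_1$ stays bounded as $\varepsilon\to0$. Thus $g\in H^{t+1}$.
\end{proof}

The space $\G_N$ consists of the smooth sections of a vector bundle over $S$, so its dual $\G_N'$ is a space of distributional sections. The dual of $C^\infty(Z_r)$ is the space $\mathcal E'(Z_r)$ of distributions on $Z$ supported in $Z_r$. The transpose of $(L,R_N)$ is
\begin{equation}\label{transpose}
(g,\tau)\longmapsto u=Pg+R_N^t\tau ,\qquad g\in\mathcal E'(Z_r),\quad\tau\in\G_N'.
\end{equation}

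\begin{lemma}\label{optics}
There are $r_1>0$ and $c=c(N)$ such that, if $r\le r_1$, $m\ge0$ is an integer, and the distribution $u$ in (\ref{transpose}) lies in $H^{-m}$, then $\tau\in H^{-m-c-n}$.
\end{lemma}

\begin{proof}
We test $u$ against the geometric optics solutions of Lax \cite{Lax}. Fix a point of $S$, coordinates $y\in\R^{n-1}$ around it, and a unit vector $\theta_0\in\R^{n-1}$. After permuting the indices we may assume that $Y_1(\theta\cdot y)\ne0$ near the point, for all unit vectors $\theta$ near $\theta_0$. The Cauchy problem
$$
\sum_i\partial_i\Phi\,Y_i\Phi+\sum_{i,j}A_{ij}Y_i\Phi\,Y_j\Phi=0,\qquad
\Phi|_{x_1=0}=\theta\cdot y,
$$
is then non-characteristic. It has a real solution for small $x$ and for $\xi$ near the chosen point. The associated transport equations are ordinary differential equations along a vector field transverse to $\{x_1=0\}$. We take a cutoff $\chi$ on $S$ with small support around the point, and $r_1$ so small that amplitudes issuing from the support of $\chi$ stay in the domain of $\Phi$ for $|x|\le2r_1$. By compactness, finitely many such choices cover all points and all directions $\theta$.

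Let $e$ be an element of a local frame of the bundle defining $\G_N$, and put $h_\lambda=\chi e^{i\lambda\theta\cdot y}e$. Let $J_\lambda$ be the polynomial given by Lemma~\ref{formal} for $h=h_\lambda$ and $f=0$. It is $e^{i\lambda\theta\cdot y}$ times a polynomial in $\lambda$, whose degree is bounded by a number $c=c(N)$. Solving the transport equations, we obtain functions
$$
\psi_\lambda\sim e^{i\lambda\Phi}\sum_{j\ge0}\lambda^{c-j}a_j
$$
near $Z_{r_1}$ such that $L\psi_\lambda=O(\lambda^{-\infty})$ and $(\psi_\lambda-J_\lambda)|_{x_1=0}=O(\lambda^{-\infty})$. These estimates hold in $C^\infty$, uniformly in $\theta$.

We claim that $R_N\psi_\lambda=h_\lambda+O(\lambda^{-\infty})$. The Taylor polynomial of $\psi_\lambda-J_\lambda$ has the form $e^{i\lambda\theta\cdot y}\sum_{|\alpha|\le N}b_\alpha x^\alpha$, where each $b_\alpha$ has an asymptotic expansion in descending powers of $\lambda$. The $b_\alpha$ with $\alpha_1=0$ are $O(\lambda^{-\infty})$. If $\alpha_1\ge1$, the coefficient of $x^\alpha/x_1$ in $L(\psi_\lambda-J_\lambda)$ is $O(\lambda^{-\infty})$. On the other hand, it equals
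$$
\alpha_1e^{i\lambda\theta\cdot y}\bigl(i\lambda Y_1(\theta\cdot y)+Y_1+\xi_1\bigr)b_\alpha
$$
plus terms involving only the $b_\beta$ with $\beta_1<\alpha_1$. Since $Y_1(\theta\cdot y)\ne0$, induction on $\alpha_1$ shows that all the expansions vanish. This proves the claim.

The distributions $g$ and $\tau$ have finite order, so
$$
\langle\tau,h_\lambda\rangle
=\langle u,\psi_\lambda\rangle-\langle g,L\psi_\lambda\rangle+O(\lambda^{-\infty})
=O(\lambda^{m+c}).
$$
This bounds the Fourier transforms of the components of $\chi\tau$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solvable}]
Let $r\le\min(r_0,r_1)$, and let $\mathcal X_m$ be the space of pairs $(g,\tau)$ in (\ref{transpose}) for which $u\in H^{-m}$. By Lemma~\ref{optics}, $\tau$ lies in a Sobolev space whose order depends only on $m$ and $N$. The same is then true of $Pg=u-R_N^t\tau$ and, by Proposition~\ref{regularity}, of $g$. Thus $\mathcal X_m\subset H^{-\mu}\times H^{-\mu}$ for some $\mu$.

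The space $\mathcal X_m$ is complete for the norm $\|u\|_{-m}+\|(g,\tau)\|_{-\mu}$, and also for the same norm with $\mu+1$ in place of $\mu$. The open mapping theorem gives
\begin{equation}\label{closed}
\|(g,\tau)\|_{-\mu}\le C\bigl(\|u\|_{-m}+\|(g,\tau)\|_{-\mu-1}\bigr).
\end{equation}
By Rellich's theorem, the kernel of (\ref{transpose}) is finite-dimensional. This kernel decreases with $r$, so it is independent of $r$ when $r$ is small. For such $r$, any $(g,\tau)$ in the kernel has $g$ supported in $\{0\}\times S$. Take $N'\ge N$ greater than the order of $g$. Given $f$ and $h\in\G_N$, Lemma~\ref{formal} provides $J$ with $LJ=f+O(|x|^{N'})$ and $R_NJ=h$. Then
$$
0=\langle g,LJ\rangle+\langle\tau,R_NJ\rangle=\langle g,f\rangle+\langle\tau,h\rangle .
$$
As $f$ and $h$ are arbitrary, the kernel is zero.

Rellich's theorem now allows us to drop the last term in (\ref{closed}). Every bounded subset of $\mathcal E'(Z_r)$ is bounded in some $H^{-m}$, so its preimage under (\ref{transpose}) is bounded. A continuous linear map between Fr\'echet spaces is surjective if and only if preimages of bounded sets under its transpose are bounded \cite[26.1]{MV}. This completes the proof.
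\end{proof}

\section{Metrizations of hypersurface geometries}

\begin{proof}[Proof of Theorem~B]
Theorem~\ref{solvable} gives a real solution of $L\varphi=0$ with $R_N\varphi=h$. In the reversible case, with $h$ even, we replace $\varphi$ by its even part, which is again a solution by Proposition~\ref{equation}. Since $\varphi(0,\cdot)=h(0,\cdot)$, the integrand $\varphi$ is elliptic near the origin. Lemma~\ref{formal} shows that $h$ determines the Taylor polynomial of order $N$ of any solution.

It remains to prove that the members minimize, which we do by the classical method of fields of extremals. For $\xi\in S$ and small $t$, let $\Sigma_{t,\xi}$ be a small piece of the member through $t\xi$ with conormal $\xi$, written as a graph over $\xi^\perp$. Send $(y,t,\xi)$, with $y\in\xi^\perp$, to the contact element of $\Sigma_{t,\xi}$ over $y$. This map is the identity of $S$ for $y=0$ and $t=0$. For fixed $\xi$, the differential at zero of its base point with respect to $(y,t)$ is the identity of $\xi^\perp\oplus\R\xi$. The map is therefore a diffeomorphism onto a neighborhood of $\{0\}\times S$.

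It follows that there is a ball $U$ with two properties. Every connected piece of a member in $U$ lies in some $\Sigma_{t,\xi}$. For each fixed $\xi$, the $\Sigma_{t,\xi}$ meet $U$ in the level sets of a function $u$ without critical points.

By (\ref{div}), the vector field $V=\varphi_\xi(x,du)$ is divergence-free in $U$. Convexity and Euler's identity give $\nu(V)\le\varphi(x,\nu)$ for every covector $\nu$, with equality when $\nu$ is a positive multiple of $du$. A piece of $\Sigma_{t,\xi}$ and any competitor in $U$ have the same flux of $V$. This flux equals the area of the former and is at most the area of the latter.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\epsilon_{n-1}$ be the volume of the Euclidean unit ball of dimension $n-1$. The Holmes--Thompson area integrand of a Minkowski norm $F$ is given by the volumes of the projections of its dual unit ball \cite{AT}. By Cauchy's projection formula it equals
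\begin{equation}\label{HT}
\frac1{2\epsilon_{n-1}}\int_S|\xi\cdot v|\,\mathcal M(F)(v)\,dv,
\qquad\mathcal M(F)=\det(\nabla^2F+F\,I),
\end{equation}
where $\nabla^2$ is the Hessian on $S$. The cosine transform of a smooth positive function is elliptic (see the proof of Theorem~2.2 in \cite{AB10}). We may therefore apply Theorem~B, with $N=0$, to the integrand of the given norm $F_0$. We obtain an even elliptic integrand $\varphi$ for which the members minimize, and we have to show that it comes from a Finsler metric.

The cosine transform is an automorphism of the space of smooth even functions on $S$ \cite[Chapter~3]{Gr}. Hence there are even functions $f_x$, smooth in all variables, such that $\varphi(x,\cdot)$ is given by (\ref{HT}) with $f_x$ in place of $\mathcal M(F)$. Moreover, $f_0=\mathcal M(F_0)$. At any Minkowski norm, the linearization of $\mathcal M$ is a self-adjoint elliptic operator whose kernel consists of the linear functions (see \cite{CY}). It is therefore invertible on even functions. The implicit function theorem in $C^{2,\alpha}(S)$ gives even solutions of $\mathcal M(F_x)=f_x$ near $F_0$, for $x$ near the origin. Each $F_x$ is a Minkowski norm, by elliptic regularity and its closeness to $F_0$. Applying the implicit function theorem in every $C^{j,\alpha}(S)$ at each $F_x$ shows that $F_x(v)$ is smooth in $(x,v)$. This is the required metric.

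The Hausdorff area integrand of a norm $F$ is, for $|\xi|=1$,
$$
(n-1)\,\epsilon_{n-1}\Bigl(\int_{S\cap\xi^\perp}F^{1-n}\Bigr)^{-1}
$$
(see \cite{AT}). It is elliptic when $F=F_0$ is Euclidean, so Theorem~B again provides an even integrand $\varphi$ extending it. The Funk transform is also an automorphism of the smooth even functions \cite[Chapter~3]{Gr}. Applying its inverse to $1/\varphi(x,\cdot)$ determines $F_x^{1-n}$ as a smooth function of all variables. For $x$ near the origin, $F_x$ is close to $F_0$ and is thus a Minkowski norm.
\end{proof}

\section{Twisted equators on the sphere}

Let $n\ge3$, and write the points of $\R^{n+1}=\C^2\oplus\R^{n-3}$ as $x=(x',x'')$. For $x,\gamma\in S^n$, let $z$ be the Hermitian product of $x'$ and $\gamma'$, and define
$$
G_\varepsilon(x,\gamma)=\operatorname{Re}\bigl(e^{-i\varepsilon|z|^2}z\bigr)+x''\cdot\gamma'',
\qquad\Sigma_\gamma=\{x\in S^n:G_\varepsilon(x,\gamma)=0\}.
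$$
For $\varepsilon=0$ these hypersurfaces are the equators. In that case the map $(x,\gamma)\mapsto[d_xG_\varepsilon]$ is a diffeomorphism from $\{G_\varepsilon=0\}$ to $S^*S^n$, and the projection $(x,\gamma)\mapsto\gamma$ is a submersion. By compactness, both facts persist for small $\varepsilon$. Since $G_\varepsilon$ is odd in each variable, we obtain reversible analytic hypersurface geometries on $S^n$ and $\R P^n$ whose leaves are the fibers of a fibration. An integrand on $\R P^n$ lifts to $S^n$, so Theorem~C follows from the next result.

\begin{proposition}
If $\varepsilon\ne0$ is small, there is no positive convex integrand on $S^n$ for which all the $\Sigma_\gamma$ are extremal.
\end{proposition}

\begin{proof}
Suppose that $\varphi$ is such an integrand. The group $U(2)$ acts on the first factor and permutes the cooriented hypersurfaces $\Sigma_\gamma$. Extremality is a linear condition on $\varphi$, so after averaging we may assume that $\varphi$ is $U(2)$-invariant. We use the round metric to identify vectors with covectors and densities with functions.

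Take $\gamma'=(1,0)$ and $\gamma''=0$, so that $z=x_1'$. Let $\nu$ be the unit conormal of $\Sigma=\Sigma_\gamma$, and put $\bn=\varphi_\xi(x,\nu)$. Consider the Killing field $W=(ix',0)$. If $u$ is a smooth function with $du(W)=0$, the maps
$$
\Psi_t(x)=(e^{itu(x)}x',x'')
$$
are diffeomorphisms of $S^n$. The differential of $\Psi_t$ at $x$ is $I+tW\otimes du$ followed by an element of $U(2)$. It has determinant one, and the area of $\Psi_t(\Sigma)$ is
$$
\int_\Sigma\varphi\bigl(x,\nu-t\,\nu(W)\,du\bigr)\,d\sigma .
$$
Since $\Sigma$ is extremal,
\begin{equation}\label{flux}
\int_\Sigma\nu(W)\,du(\bn)\,d\sigma=0 .
\end{equation}

We apply this to $u=|z|^2/|x'|^2$. When $n>3$ this function is singular on $\{x'=0\}$, which meets $\Sigma$ in a set of measure zero. Multiply it by $\beta(|x'|^2/\delta)$, where $\beta$ vanishes near zero and equals one on $[1,\infty)$. The differentials of these products are $O(1/|x'|)$ uniformly in $\delta$, while $|W|=|x'|$. Hence (\ref{flux}) holds for $u$ by dominated convergence.

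At a point with $x'\ne0$, let $E\subset T_xS^n$ be the complex line in $\C^2$ orthogonal to $x'$. The stabilizer of $x$ in $U(2)$ is a circle that rotates $E$ and fixes its orthogonal complement. The $E$-components of $\bn$ and $\nu$ are therefore related by $\bn_E=a\,\nu_E$. Since $\varphi(x,\cdot)$ is convex and even in the $E$-component, we may take $a\ge0$. The gradient of $u$ lies in $E$, so
$$
du(\bn)=a\,\langle du,\nu\rangle .
$$

Where $z\ne0$, write $z=|z|e^{i\vartheta}$. Then $G_\varepsilon=|z|\cos(\vartheta-\varepsilon|z|^2)$, and along $\Sigma$
$$
\nu=\kappa\,(d\vartheta-\varepsilon\,d|z|^2)
$$
for a nowhere vanishing function $\kappa$. In particular $\nu(W)=\kappa$. The gradient of $u$ is orthogonal to those of $\vartheta$ and $|x'|^2$, and $|z|^2=|x'|^2u$. The integrand in (\ref{flux}) is therefore almost everywhere equal to
$$
-\varepsilon\,a\,\kappa^2\,|x'|^2\,|du|^2 ,
$$
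which does not change sign.

At the point of $\Sigma$ with $x'=(0,1)$ and $x''=0$, the conormal lies in $E$. Euler's identity then gives $a=\varphi(x,\nu)>0$. At the nearby points of $\Sigma$ with $z\ne0$ we still have $a>0$, and $du\ne0$ there. This contradicts (\ref{flux}).
\end{proof}

\section{Families of higher codimension}

In higher codimension the obstruction is already visible in the Taylor series.

\begin{proof}[Proof of Theorem~D]
Put $c=n-\ell\ge2$, and write the points of $\R^n$ as $(x,y)\in\R^\ell\times\R^c$. Near the horizontal plane through the origin, the members of a family are graphs $y=\Phi(x,a)$. We parameterize them by $a=(y_0,p_0)\in\R^c\times\R^{\ell c}$, so that
\begin{equation}\label{normal}
\Phi(x,a)=y_0+p_0x+O(|x|^2).
\end{equation}
Thus $\Phi$ consists of $c$ functions of $q=\ell+c+\ell c$ variables. On graphs, an integrand is given by a single function $\mathcal L(x,y,p)$, also of $q$ variables.

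If the integrand is elliptic, the $c\times c$ matrix $(\partial^2\mathcal L/\partial p^\alpha_1\partial p^\beta_1)$ is invertible, and the Euler--Lagrange equations can be solved for $\partial^2\Phi/\partial x_1^2$. Differentiate them up to $r-2$ times in $(x,a)$. We argue by induction, first on the total order and then on the number of $x_1$-derivatives. This shows that the $r$-jet of $\Phi$ at the origin is a rational function of the $r$-jet of $\mathcal L$ and of those derivatives of $\Phi$, of order at most $r$, that involve $x_1$ at most once.

Let $b_j=\binom{r+j}{j}$. The data just listed consist of at most $b_q+2cb_{q-1}$ numbers. The $r$-jets of the form (\ref{normal}) make up an affine space of dimension at least $cb_q-2cb_{q-1}$. Since $c\ge2$ and $b_{q-1}/b_q=q/(r+q)$ tends to zero, the first number is smaller than the second when $r$ is large. For such $r$, the jets of families of extremals lie in a proper algebraic subset of that affine space.

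Choose a jet outside this subset and close to the jet of $y_0+p_0x$. Realize it by adding to $y_0+p_0x$ a small polynomial multiplied by a fixed cutoff function of $(x,a)$. The map $(x,a)\mapsto(x,\Phi,\partial_x\Phi)$ is a small compactly supported perturbation of a diffeomorphism, and hence is a diffeomorphism. The graphs of the $\Phi(\cdot,a)$, together with the $\ell$-planes that are not graphs over $\R^\ell$, form the required family.
\end{proof}

\section{Final remarks}

The proof of Theorem~\ref{solvable} never uses the fact that $A$ comes from a foliation. It applies to any smooth symmetric matrix function of degree one with $A\xi=0$. Since the right-hand side is arbitrary, the anisotropic mean curvature $L\varphi$ of the members can also be prescribed freely.

In one respect our results say less than those of \cite{AB10} do for surfaces. There, all reversible solutions are given by an explicit integral formula. Here, the solutions are characterized by a linear equation and their jets of each finite order are parameterized, but we have no closed formula for them.

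\begin{question}
Is there an integral formula for all the elliptic integrands whose extremals include the members of a given hypersurface geometry?
\end{question}

The obstruction in Theorem~C uses the compactness of the members, so it leaves the following case undecided.

\begin{question}
Consider a reversible hypersurface geometry on $\R^n$, $n\ge3$, whose leaves are the fibers of a fibration and whose members are properly embedded copies of $\R^{n-1}$. Is there a Finsler metric on all of $\R^n$ for which the members are minimal?
\end{question}

\end{document}
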